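\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\qedsymbol}{$\blacksquare$}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dv}{div}
\allowdisplaybreaks

\begin{document}

\title{Strong solutions of stochastic partial differential equations with nonlinear gradient noise\\ without monotonicity}
\author{Claude}
\date{Autonomous unpublished manuscript}
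\maketitle

\begin{abstract}
We study scalar stochastic partial differential equations (SPDEs) with nonlinear gradient noise,
\[
du=\big[\dv a(t,x,\nabla u)+F(t,u)\big]dt+b(t,x,\nabla u)\,dW+G(t,u)\,d\widetilde W ,
\]
on a bounded domain, where $F$ and $G$ are Lipschitz in $L^2$. The variational theory of such equations rests on a joint monotonicity condition for $a$ and $b$, the nonlinear form of stochastic parabolicity. We prove that existence does not need this condition. If $a$ and $b$ are continuous in the gradient and satisfy the usual coercivity and growth bounds, then every initial value in $L^2$ has a probabilistically strong variational solution. We also give an exact criterion for this solution to be unique; when the criterion fails there is a continuum of strong solutions. In particular, for $du=\dv a(\nabla u)dt+b(\nabla u)dW$ the monotonicity condition of Pardoux, Krylov and Rozovskii is necessary and sufficient for pathwise uniqueness for all initial values. The proofs combine a topological construction of monotone graphs, plane waves carried by the Wiener process, and the Baire category theorem.
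\end{abstract}

\tableofcontents

\section{Introduction}

Let $\OO$ be a bounded open subset of $\R^d$, $d\ge1$. Let $\alpha\in(1,\infty)$ and $\alpha'=\alpha/(\alpha-1)$. The spaces $H=L^2(\OO)$ and $V=W^{1,\alpha}_0(\OO)\cap H$ give a Gelfand triple
\[
V\subseteq H\subseteq V^* .
\]
Let $W$ and $\widetilde W$ be independent cylindrical Wiener processes on separable Hilbert spaces $U$ and $\widetilde U$, defined on $(\Omega,\mathcal F,\mathbb P)$. We denote by $\{\mathcal F_t\}$ the augmented filtration \emph{generated by these two processes}. We identify $L^2(\OO;U)$ with the space $L_2(U,H)$ of Hilbert--Schmidt operators.

For a fixed $T>0$ we consider the It\^o equation
\begin{equation}\label{spde}
\begin{cases}
du=\big[\dv a(t,x,\nabla u)+F(t,u)\big]dt+b(t,x,\nabla u)\,dW+G(t,u)\,d\widetilde W,\\
u(0)=u_0\in H,
\end{cases}
\end{equation}
with zero Dirichlet boundary condition. Here $a$ takes values in $\R^d$, $b$ takes values in $U$, the maps $F$ and $G$ are Lipschitz on $H$, and all coefficients may be random.

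\medskip

The variational approach of Pardoux \cite{P} and Krylov and Rozovskii \cite{KR}, which builds on the work of Minty \cite{M}, has four hypotheses: continuity, coercivity, growth and monotonicity. The first three give the equation a meaning and provide the energy estimate. The fourth is used to identify the weak limits of the nonlinear terms and to prove uniqueness. For \eqref{spde} it is the inequality
\begin{equation}\label{mono}
2\big(a(p)-a(q)\big)\cdot(p-q)\ \ge\ |b(p)-b(q)|_U^2,\qquad p,q\in\R^d .
\end{equation}
For smooth coefficients, \eqref{mono} says that every linearization of the equation is stochastically parabolic, possibly in a degenerate way.

Much of the later theory is devoted to weakening the fourth hypothesis. Liu and R\"ockner \cite{LR,LR2} introduced local monotonicity, and gradient noise was studied in that setting in \cite{NS,GHV}. Vallet and Zimmermann \cite{VZ} treated a pseudo-monotone drift. R\"ockner, Shang and Zhang \cite{RSZ} proved well-posedness for fully local monotone coefficients. They also constructed probabilistically weak solutions for pseudo-monotone drifts when the noise coefficient is continuous on $H$; for gradient noise they again assume local monotonicity. Other quasilinear equations are treated in \cite{HZ,DG,AV}. These extensions keep a monotonicity or parabolicity condition on the terms of highest order. They do not decide, for instance, whether
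\begin{equation}\label{heat}
du=\Delta u\,dt+b(\nabla u)\,dW
\end{equation}
has a solution for every initial value when $b$ is smooth and bounded but its Lipschitz constant exceeds $\sqrt2$.

Without noise, equations that violate \eqref{mono} are called forward--backward equations. Young measure solutions were constructed in \cite{KP,D}. Weak solutions were obtained by H\"ollig \cite{Ho} and K.~Zhang \cite{Z} in one dimension, and by Kim and Yan \cite{KY1,KY2} in higher dimensions, for particular classes of fluxes and regular initial values. See \cite{Y,GKY} for non-uniqueness results for systems.

\medskip

In this paper we determine what condition \eqref{mono} is needed for. We show that it is not needed for existence: continuity, coercivity and growth alone give a probabilistically strong variational solution of \eqref{spde} for every $u_0\in H$ (Theorem \ref{main}). We show that it is exactly what is needed for uniqueness: a solution $u$ is unique if and only if \eqref{mono} holds with $p=\nabla u$ and all $q$, almost everywhere (Theorems \ref{dich} and \ref{conv}). To our knowledge, even the existence of probabilistically weak solutions of \eqref{heat} was unknown in this generality. The result also contrasts with the finite-dimensional theory, where an equation with continuous coefficients may have no strong solution \cite{Ba}.

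\medskip

Our approach is the following. We write the principal part of \eqref{spde} as the linear equation $du=\dv\sigma\,dt+\beta\,dW$, together with the constraint that $z=(\nabla u,\sigma,\beta)$ lies in the graph $K$ of $(a,b)$. It\^o's formula singles out the quadratic form
\[
Q(\xi,\sigma,\beta)=2\sigma\cdot\xi-|\beta|_U^2 .
\]
Condition \eqref{mono} means that $Q\ge0$ on $K-K$. If $Q(e,\tau,\gamma)=0$, the linear equation has adapted plane waves with phase $e\cdot x+(\gamma,W(t))_U$, because the It\^o correction is balanced exactly by the flux. Superposing such waves, we can approximate any state in a certain hull $L$ of $K$ by states in $K$.

In Part I we first prove, by a degree argument, that every finite monotone subset of $L$ extends to a maximal monotone graph \emph{inside} $L$. The classical theory then gives many strong solutions with values in $L$. Next we use the Baire category theorem to find a limit $u$ of such solutions near which the gradient and the noise coefficient cannot oscillate. Finally, if $u$ did not solve \eqref{spde}, we could add waves and correct them with suitably chosen monotone graphs so that an oscillation survives. In Part II the same graphs are used to produce different solutions.

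Several ideas come from earlier work. Solving a monotone equation first and then adding oscillations is the strategy of \cite{Z,KY1,KY2}. Laminates and the Baire category method are standard in the theory of differential inclusions \cite{DM,Ki,MS,DS}. Adapted convex integration was developed for fluid equations in \cite{BFH,HZZ}. The extension of monotone sets by fixed point arguments goes back to \cite{DF}. The ingredients specific to the present problem are the waves for nonlinear gradient noise and the geometry of the form $Q$ in Lemmas \ref{ess}--\ref{face}.

\medskip

Section \ref{app} applies the results to \eqref{heat}, to the $p$-Laplace equation with large gradient noise, and to stochastic forward--backward equations. The letters $c$ and $C$ denote positive constants, and $C$ may change at each occurrence. The arrow $\wto$ denotes weak convergence.

\section{Part I: Existence}

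\subsection{Hypotheses and Main Results}

Let $Y=\Omega\times[0,T]\times\OO$, with points $y=(\omega,t,x)$ and measure $\mu=\mathbb P\otimes dt\otimes dx$, and let $Y_t=\Omega\times[0,t]\times\OO$. We equip $Y$ with the $\mu$-completion of $\mathcal P\otimes\mathcal B(\OO)$, where $\mathcal P$ is the predictable $\sigma$-field. Thus \emph{every measurable function on $Y$ has a predictable version}. The spaces $L^q(Y)$, $1\le q<\infty$, are separable.

We assume that the following conditions hold for some $f\in L^1(Y;\R_+)$ and $c_1,c_2>0$.
\begin{itemize}
\item[(H1)] Continuity: the maps $a:Y\times\R^d\to\R^d$ and $b:Y\times\R^d\to U$ are measurable in $y$ and continuous in $p\in\R^d$.
\item[(H2)] Coercivity: for all $y$ and $p$,
\[
2a(y,p)\cdot p-|b(y,p)|_U^2\ge c_1|p|^\alpha-f(y).
\]
\item[(H3)] Growth: for all $y$ and $p$,
\[
|a(y,p)|^{\alpha'}\le c_2|p|^\alpha+f(y).
\]
\item[(H4)] Lower order terms: $F$ and $G$ are predictable maps from $\Omega\times[0,T]\times H$ to $H$ and $L_2(\widetilde U,H)$ respectively. They are Lipschitz in the last variable, uniformly in $(\omega,t)$, and $F(\cdot,0)$, $G(\cdot,0)$ are square integrable on $\Omega\times[0,T]$.
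\end{itemize}

\begin{definition}
A \emph{solution} of \eqref{spde} is a continuous $H$-valued $\{\mathcal F_t\}$-adapted process
\[
u\in L^\alpha(\Omega\times[0,T];V)\cap L^2(\Omega\times[0,T];H)
\]
which satisfies the integrated form of \eqref{spde} in $V^*$ for all $t\in[0,T]$, $\mathbb P$-a.s.
\end{definition}

This is the usual notion of variational solution \cite{LR2,RSZ}. By our choice of the filtration, every solution is probabilistically strong. The main result of this part is the following.

\begin{theorem}\label{main}
Suppose that (H1)--(H4) hold. Then for every $u_0\in H$ equation \eqref{spde} has a solution. Every solution satisfies
\begin{equation}\label{mom}
\EE\sup_{t\le T}\|u(t)\|_H^2+\EE\int_0^T\|\nabla u(t)\|_{L^\alpha}^\alpha\,dt\le C\big(1+\|u_0\|_H^2\big).
\end{equation}
\end{theorem}

\begin{remark}
No regularity of $\partial\OO$ and no compactness of $V\subseteq H$ is required. On the other hand, the proof uses that the equation is scalar, that $a$ and $b$ depend on $u$ only through $\nabla u$, and that $W$ and $\widetilde W$ are independent. We make no claim about systems, or about the convergence of Galerkin approximations.
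\end{remark}

\subsection{Proofs of the Main Results}

We first study the geometry of the coefficients for fixed $y$. We then introduce relaxed solutions and construct the waves. The proof ends with the category argument.

\subsubsection*{The hull of the coefficients}

Let $Z=\R^d\times\R^d\times U$. We write its points as $z=(\xi,\sigma,\beta)$, and also use $\xi(z),\sigma(z),\beta(z)$ for the components. Put
\[
Q(z)=2\sigma\cdot\xi-|\beta|^2,\qquad E(z)=|\xi|^\alpha+|\sigma|^{\alpha'}+|\beta|^2,\qquad D(z,S)=\inf_{w\in S}E(z-w).
\]
The function $E$ is convex, and Young's inequality gives, for every $\delta>0$,
\begin{equation}\label{young}
E(z+h)\le C\big(E(z)+E(h)\big),\qquad |Q(z+h)-Q(z)|\le\delta E(z)+C_\delta E(h).
\end{equation}
Consequently, for $\vartheta>0$, $k\ge0$ and $z,w\in Z$,
\begin{equation}\label{near}
Q(w)\ge\vartheta E(w)-k\quad\Longrightarrow\quad Q(z)\ge c_\vartheta E(z)-k-C_\vartheta E(z-w).
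\end{equation}
Let $\kappa_y(p)=(p,a(y,p),b(y,p))$ and $K_y=\kappa_y(\R^d)$. By (H2) and (H3) we have $|b|^2\le C(|p|^\alpha+f)$. Hence every $w\in K_y$ satisfies the left side of \eqref{near} with a fixed $\vartheta$ and with $k=k(y):=Cf(y)$.

A vector $\ell\in Z$ is \emph{null} if $Q(\ell)=0$. A set is \emph{null-convex} if it contains the segment between any two of its points whose difference is null. It is \emph{monotone} if $Q(z-z')\ge0$ for any two of its points. The function $Q(\cdot-v)$ is affine on lines with null direction, so
\[
C_v:=\{z\in Z: Q(z-v)\ge0\}
\]
is null-convex for every $v\in Z$.

A \emph{laminate} is a finite family $(\theta_j,z_j)$ of weights and points, obtained from the single pair $(1,0)$ by finitely many \emph{splittings}. A splitting replaces one pair $(\theta,w)$ by
\[
\big(s\theta,\;w+(1-s)\ell\big)\quad\text{and}\quad\big((1-s)\theta,\;w-s\ell\big),
\]
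where $0<s<1$ and $\ell$ is null; $\ell=0$ is allowed. Every laminate satisfies
\begin{equation}\label{lam}
\sum_j\theta_j=1,\qquad\sum_j\theta_jz_j=0,\qquad\sum_j\theta_jQ(z+z_j)=Q(z)\quad(z\in Z).
\end{equation}
Fix a countable family $\Lambda$ of laminates which, for each $N$, is dense among the laminates with $N$ members. The \emph{hull} of $K_y$ is
\[
L_y:=\Big\{z\in Z:\ \inf\sum_j\theta_jD(z+z_j,K_y)=0\Big\},
\]
where the infimum is over all laminates. Since $D(\cdot,S)$ is upper semicontinuous, it may be taken over $\Lambda$. Therefore $\{(y,z):z\in L_y\}$ is measurable in $Y\times Z$.

Until the end of Lemma \ref{face} we fix $y$ and omit it from the notation.

\begin{lemma}\label{hull}
The set $L$ is closed and null-convex, it contains $K$, and its bounded closed subsets are compact. There is $c>0$, independent of $y$, such that $Q\ge cE-k$ on $L$.
\end{lemma}

\begin{proof}
Clearly $K\subseteq L$. Closedness follows from \eqref{young}. Null-convexity follows by performing one splitting and attaching a laminate to each of the two resulting points.

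Let $z\in L$ and $0<\delta<1$. Choose a laminate and points $w_j\in K$ such that $\sum_j\theta_jE(z+z_j-w_j)<\delta$. By \eqref{near} and \eqref{lam},
\[
c\sum_j\theta_jE(z+z_j)\le Q(z)+k+C\delta .
\]
Jensen's inequality and the limit $\delta\to0$ give $Q(z)\ge cE(z)-k$. We also obtain
\begin{equation}\label{tight}
\sum_j\theta_jE(w_j)\le C\big(1+k+E(z)\big),\qquad E\Big(z-\sum_j\theta_jw_j\Big)<\delta .
\end{equation}
Since $E(w)/|w|\to\infty$ as $|w|\to\infty$, the terms with $|w_j|>R$ contribute arbitrarily little to $\sum_j\theta_jw_j$ when $R$ is large, uniformly for $z$ in a bounded set. The sum of the other terms lies in the closed convex hull of $\{0\}\cup\{w\in K:|w|\le R\}$, which is compact. Thus bounded subsets of $L$ are totally bounded.
\end{proof}

For $0\le\eps\le1$ let $\pi_\eps(z)=\xi+\eps|\sigma|^{\alpha'-2}\sigma$. Lemma \ref{hull} and Young's inequality give, for $z\in L$ and $v\in Z$,
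\begin{gather}
Q(z-v)\ge\tfrac c2E(z)-k-CE(v),\label{far}\\
2\sigma\cdot\pi_\eps(z)\ge cE(z)-k,\qquad C^{-1}|\pi_\eps(z)|^\alpha\le E(z)\le C\big(|\pi_\eps(z)|^\alpha+k\big).\label{proper}
\end{gather}
Since $\sigma\mapsto|\sigma|^{\alpha'-2}\sigma$ is strictly monotone, we also have, for $\eps>0$ and $z,z'\in Z$,
\begin{equation}\label{inj}
\pi_\eps(z)=\pi_\eps(z'),\ z\ne z'\quad\Longrightarrow\quad Q(z-z')<0 .
\end{equation}

\subsubsection*{Monotone graphs in the hull}

A \emph{test map} is a continuous map $\phi:Z\to\R^d$ such that $\phi(z)\cdot\sigma>0$ for all $z\in L$ outside a bounded set. By \eqref{proper}, $\pi_\eps-p$ is a test map for every $p\in\R^d$. A closed set $S\subseteq L$ is \emph{essential} if every test map has a zero in $S$. A closed subset of $L$ containing an essential set is essential. A set of the form $\{p\}\times\Sigma\times\{\beta_0\}$, with $\Sigma\subseteq\R^d$ nonempty, compact and convex, is called \emph{vertical}.

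\begin{lemma}\label{ess}
\begin{itemize}
\item[(i)] Let $m:\R^d\to L$ be continuous with $\pi_\eps\circ m=\mathrm{id}$ for some $\eps\in[0,1]$. Then $m(\R^d)$ is essential. In particular $K$ and $L$ are essential.
\item[(ii)] If an essential set $S$ is disjoint from a vertical set $\Gamma$, then there is $w\in S$ such that $Q(w-z)<0$ for all $z\in\Gamma$.
\item[(iii)] Let $S$ be essential and $v\in L$. Let $N$ be the union of $\{v\}$ and of all segments $[v,w]$ with $w\in S$ and $Q(w-v)=0$. Then
\[
T_vS:=(S\cap C_v)\cup N
\]
is an essential subset of $L\cap C_v$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The image is closed, being the set of fixed points of $m\circ\pi_\eps$. Let $\phi$ be a test map. For $p$ on a large sphere, both $p$ and $\phi(m(p))$ have positive scalar product with $\sigma(m(p))$. The segment between them therefore avoids $0$. Hence $\phi\circ m$ has Brouwer degree one on the corresponding ball, and it has a zero.

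(ii) Write $\Gamma=\{p\}\times\Sigma\times\{\beta_0\}$, and let $P$ be the nearest point projection onto $\Sigma$. The map $\xi-p+\sigma-P\sigma$ is a test map. Let $w=(\xi,\sigma,\beta)\in S$ be one of its zeros. For $z\in\Gamma$,
\[
Q(w-z)=-2(\sigma-\sigma(z))\cdot(\sigma-P\sigma)-|\beta-\beta_0|^2\le-2|\sigma-P\sigma|^2-|\beta-\beta_0|^2 .
\]
The right side is negative because $w\notin\Gamma$.

(iii) By \eqref{far} and Lemma \ref{hull}, the sets $S^-=\{w\in S:Q(w-v)\le0\}$ and $N$ are compact, and $N\subseteq L\cap C_v$. Suppose that a test map $\phi$ has no zero in $T_vS$. Then it has no zero in the open $\delta$-neighbourhood $N_\delta$ of $N$, for some $\delta>0$. Like $N$, this neighbourhood is star-shaped with respect to $v$.

The closed sets $C_v$ and $S^-\setminus N_\delta$ are disjoint. Choose a continuous $\chi:Z\to[0,1]$ which equals $1$ on the first and $0$ on the second, and put
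\[
\widetilde\phi(z)=\phi\big(v+\chi(z)(z-v)\big).
\]
This is a test map, because it agrees with $\phi$ on $C_v$ and $L\setminus C_v$ is bounded. It has no zero in $S\cap C_v$. For $z\in S^-$ the point $v+\chi(z)(z-v)$ lies in $N_\delta$, so there is no zero in $S^-$ either. This contradicts the assumption that $S$ is essential.
\end{proof}

By a \emph{monotone graph} we mean a monotone set $M=m(\R^d)$, where $m:\R^d\to L$ is continuous and $\pi_1\circ m=\mathrm{id}$. Thus monotone graphs are, by definition, contained in $L$.

\begin{lemma}\label{graph}
\begin{itemize}
\item[(i)] If $M$ is a monotone graph and $0<\eps\le1$, then $\pi_\eps:M\to\R^d$ is a homeomorphism.
\item[(ii)] Every finite monotone subset of $L$ is contained in a monotone graph.
\item[(iii)] For $p\in\R^d$ and $\eps>0$ there is a monotone graph $M\ni\kappa(p)$ such that $|z-\kappa(p)|<\eps$ for all $z\in M$ with $\xi(z)=p$.
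\end{itemize}
\end{lemma}

\begin{proof}
Let $M$ be any essential monotone set and $\eps>0$. The map $\pi_\eps:M\to\R^d$ is onto because $\pi_\eps-p$ is a test map. It is injective by \eqref{inj}, and proper by \eqref{proper} and Lemma \ref{hull}. So it is a homeomorphism. Together with Lemma \ref{ess}(i), this proves (i) and shows that the monotone graphs are exactly the essential monotone sets.

(ii) If $S$ is essential and null-convex and $v\in S$, then $T_vS\subseteq S\cap C_v$. Hence
\begin{equation}\label{cut}
S\cap C_v\ \text{ is again essential and null-convex.}
\end{equation}
Let $\{v_1,\dots,v_n\}\subseteq L$ be monotone. Applying \eqref{cut} $n$ times, we see that $L'=L\cap C_{v_1}\cap\dots\cap C_{v_n}$ is essential and null-convex. The zeros of a test map in $L$ form a compact set, so the intersection of a chain of essential sets is essential. By Zorn's lemma, $L'$ contains a minimal essential null-convex set $M$.

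For $v\in M$, minimality and \eqref{cut} give $M\subseteq C_v$. Thus $M$ is monotone. If some $v_i$ were not in $M$, Lemma \ref{ess}(ii) with $\Gamma=\{v_i\}$ would contradict $M\subseteq C_{v_i}$.

(iii) Put $z_*=\kappa(p)$. Call an essential set $S$ \emph{$\eta$-thin} if $|z-z_*|<\eta$ for all $z\in S$ with $\xi(z)=p$. By compactness the same bound then holds for all $z\in S$ with $|\xi(z)-p|\le r$, for some $r>0$. Given a unit vector $e$ and $0<s<r$, choose $v\in S$ with $\xi(v)=p+se$.

We claim that $T_vS$ is $2\eta$-thin if $s$ is small. Consider a point $z=v+t(w-v)$ with $\xi(z)=p$, where $0\le t\le1$, $w\in S$ and $Q(w-v)=0$. If $|\xi(w)-p|\le r$, then $|z-z_*|<\eta$ by convexity. Otherwise $t\le s/r$, while $|w-v|$ is bounded independently of $s$ by \eqref{far}. This proves the claim.

The set $T_{z_*}K$ meets $\{\xi=p\}$ only in $z_*$, so it is $\eta$-thin for every $\eta$. Starting from it, perform the above operation once for each of the $2d$ vectors $e=\pm e_i$. We obtain points $v_1,\dots,v_{2d}$ within distance $4^d\eta$ of $z_*$. By null-convexity, the set obtained after $j$ steps lies in $C_{z_*}\cap C_{v_1}\cap\dots\cap C_{v_j}$. Hence $\{z_*,v_1,\dots,v_{2d}\}$ is monotone, and it lies in a monotone graph $M$.

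Let $z\in M$ with $\xi(z)=p$. The inequality $Q(z-z_*)\ge0$ gives $\beta(z)=b(p)$. The inequalities $Q(v_j-z)\ge0$ give $(\sigma(z)-a(p))\cdot e\le4^d\eta$ for all $e=\pm e_i$. It remains to take $\eta$ small.
\end{proof}

For $\zeta\in L$ let
\[
\Phi=\{z\in L:\xi(z)=\xi(\zeta),\ \beta(z)=\beta(\zeta)\}.
\]
Differences of points of $\Phi$ are null, so $\Phi$ is a vertical set. The smallest face of $\Phi$ containing $\zeta$ is
\begin{equation}\label{gam}
\Gamma=\{z\in\Phi:\ \zeta+t(\zeta-z)\in\Phi\text{ for some }t>0\}.
\end{equation}
Faces of finite-dimensional compact convex sets are closed, so $\Gamma$ is vertical too.

Fix a countable family $\mathfrak B$ of closed balls whose interiors form a base of the topology of $Z$. For $B\in\mathfrak B$ put
\[
L^B=\{v\in L:\ Q(v-w)\ge0\text{ for some }w\in L\cap B\}.
\]
This set is closed, because $L\cap B$ is compact. By Lemma \ref{graph}(ii), it is the union of all monotone graphs which meet $B$. The next lemma is the key step. It says that if $\Gamma$ misses $K$, then a fixed part of the mass at $\zeta$ can be moved by laminates onto monotone graphs which miss $\Gamma$.

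\begin{lemma}\label{face}
Suppose that $\Gamma\cap K=\emptyset$. Then there are $B\in\mathfrak B$ and a rational $r\in(0,1)$ with the following properties.
\begin{itemize}
\item[(a)] $Q(w-z)<0$ for all $w\in B$ and $z\in\Gamma$. In particular $L^B\cap\Gamma=\emptyset$.
\item[(b)] For every $\delta>0$ there are a laminate $(\theta_j,z_j)\in\Lambda$, a set of indices $I$, and points $w_j\in L$ with $w_j\in L^B$ for $j\in I$, such that
\[
\sum_j\theta_jE(\zeta+z_j-w_j)+\Big|\sum_{j\in I}\theta_j-r\Big|<\delta .
\]
\end{itemize}
\end{lemma}

\begin{proof}
By density we may use arbitrary laminates in (b). It also suffices that $\sum_{j\in I}\theta_j\ge r$, since a splitting with $\ell=0$ and a smaller choice of $I$ then give equality.

By Lemma \ref{ess}(ii) there is $w_0\in K$ with $Q(w_0-\cdot)<0$ on $\Gamma$. The set $S=L\cap C_{w_0}$ is essential by \eqref{cut}, and it is disjoint from $\Gamma$. We distinguish two cases.

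Suppose first that $T_vS$ meets $\Gamma$ for some $v\in K$. Then some $\zeta_1\in\Gamma$ is an interior point of a segment $[v,w]$ with $w\in S$ and $Q(w-v)=0$. By \eqref{gam}, $\zeta$ is a convex combination, with positive weights, of $\zeta_1$ and some $\zeta_2\in\Phi$. Two splittings therefore take $\zeta$ to the points $\zeta_2,v,w\in L$. Choose $B\ni w_0$ satisfying (a). Then $w\in L^B$, and (b) holds for any positive rational $r$ less than the weight of $w$.

Suppose next that $T_vS$ misses $\Gamma$ for every $v\in K$. By Lemma \ref{ess}(ii) and (iii), for each $v\in K$ there is $w\in L\cap C_v$ with $Q(w-\cdot)<0$ on $\Gamma$. Thus $K$ is covered by the countably many sets $L^B$ for which (a) holds. Since $\zeta\in L$, there are laminates and points $w^n_j\in K$ with
\[
\sum_j\theta^n_jE(\zeta+z^n_j-w^n_j)\to0 .
\]
By \eqref{tight}, a subsequence of the measures $\nu_n=\sum_j\theta_j^n\delta_{w_j^n}$ converges weakly to a probability measure $\nu$ on $K$. Choose $B$ satisfying (a) with $\nu(L^B)>0$, and a rational $r$ with $0<r<\nu(L^B)$. For every $\delta'>0$, the open set $\{D(\cdot,L^B)<\delta'\}$ has $\nu_n$-measure greater than $r$ for large $n$. Replace the points $w_j^n$ in this set by nearby points of $L^B$. By \eqref{young}, this gives (b).
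\end{proof}

\subsubsection*{Relaxed solutions and waves}

We now let $y$ vary. A family of monotone graphs $M_y=m_y(\R^d)\subseteq L_y$ is called measurable if $y\mapsto m_y$ is measurable into the Polish space $C(\R^d;Z)$.

All choices depending on $y$ will be made with the projection and selection theorem (T3) of the Appendix, auxiliary points being selected jointly. The conditions that we impose on $(y,m)$ are measurable. Indeed, being a monotone graph in $L_y$ can be tested at rational arguments of $m$. The condition $w\in M$ means $m(\pi_1(w))=w$. The condition $M\cap B\ne\emptyset$, and the failure of the bound in Lemma \ref{graph}(iii), define $F_\sigma$ sets in $m$ and in $(m,\kappa(p))$ respectively.

Let $\HH$ be the Banach space of adapted elements of $C([0,T];L^2(\Omega;H))$, and let
\[
\ZZ=L^\alpha(Y;\R^d)\times L^{\alpha'}(Y;\R^d)\times L^2(Y;U).
\]
The space $\ZZ$ is separable and reflexive. By H\"older's inequality,
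\begin{equation}\label{lip}
Q:\ZZ\to L^1(Y)\ \text{ is Lipschitz on bounded sets.}
\end{equation}
Let $g$ and $\tilde g$ be square integrable predictable processes with values in $H$ and $L_2(\widetilde U,H)$. We say that $(u,z)$ is a \emph{pair with data} $(u_0,g,\tilde g)$ if $u\in\HH\cap L^\alpha(\Omega\times[0,T];V)$, $z=(\nabla u,\sigma,\beta)\in\ZZ$, and
\begin{equation}\label{lin}
u(t)=u_0+\int_0^t(\dv\sigma+g)\,ds+\int_0^t\beta\,dW+\int_0^t\tilde g\,d\widetilde W,\qquad t\in[0,T].
\end{equation}
This relation is linear. It is preserved under strong convergence of $u$ in $\HH$ and of the data in $L^2$, together with weak convergence of $z$ in $\ZZ$.

By It\^o's formula (T2) and the Burkholder--Davis--Gundy inequality, $u$ has an $H$-continuous version, and
\begin{equation}\label{energy}
\EE\|u(t)\|_H^2+\int_{Y_t}Q(z)\,d\mu=\|u_0\|_H^2+\EE\int_0^t\big[2(g,u)_H+\|\tilde g\|_{L_2}^2\big]ds .
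\end{equation}
For two pairs with the same initial value, \eqref{energy} applied to the difference and Gronwall's inequality give
\begin{equation}\label{comp}
\begin{split}
\EE\|u(t)-u'(t)\|_H^2\le{}& C\int_{Y_t}Q(z-z')^-\,d\mu\\
&+C\,\EE\int_0^t\big[\|g-g'\|_H^2+\|\tilde g-\tilde g'\|_{L_2}^2\big]ds,
\end{split}
\end{equation}
where the superscript denotes the negative part.

From now on $u_0$ is fixed. We call $z$ a \emph{field of $u$} if $(u,z)$ is a pair with data $(u_0,F(\cdot,u),G(\cdot,u))$. The process $u$ determines $\xi$, $\beta$ and $\dv\sigma$, but not $\sigma$ itself. It solves \eqref{spde} exactly when it has a field with $z(y)\in K_y$ a.e. We call $u$ a \emph{relaxed solution} if it has a field with $z(y)\in L_y$ a.e. For such a field, Lemma \ref{hull}, \eqref{energy} and Gronwall's inequality give
\begin{equation}\label{apriori}
\|u\|_\HH^2+\int_YE(z)\,d\mu\le C\big(1+\|u_0\|_H^2\big).
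\end{equation}

The next lemma follows from the classical monotone theory. It is proved in the Appendix.

\begin{lemma}\label{solve}
For every measurable family of monotone graphs $M_y$ there is a unique $u\in\HH$ which has a field with $z(y)\in M_y$ a.e.
\end{lemma}

We now show that every laminate can be realized by adapted waves.

\begin{lemma}\label{wave}
Let $A\subseteq Y$ be measurable and let $(\theta_j,z_j)$ be a laminate. There are pairs $(v_n,h_n)$ with zero data, and measurable partitions $A=\bigcup_jA_{n,j}$, such that
\[
v_n\to0\ \text{in }\HH,\qquad h_n-\sum_jz_j\one_{A_{n,j}}\to0\ \text{in }\ZZ,\qquad\one_{A_{n,j}}\wto\theta_j\one_A\ \text{in }L^2(Y).
\]
\end{lemma}

\begin{proof}
Consider first a single splitting, with parameter $s$ and null vector $\ell=(e,\tau,\gamma)$. Put
\[
\psi(y)=e\cdot x+(\gamma,W(t))_U\quad\text{if }e\ne0,\qquad\psi(y)=t\quad\text{if }e=0 .
\]
For every bounded $1$-periodic Borel function $\varphi$, the functions $\varphi(n\psi)$ converge weakly-$*$ in $L^\infty(Y)$ to $\int_0^1\varphi$. This is the Riemann--Lebesgue lemma in $x$ or in $t$, with the other variables fixed. Let $\rho_0$ be the $1$-periodic function equal to $1-s$ on $[0,s)$ and to $-s$ on $[s,1)$. We partition $A$ according to the value of $\rho_0(n\psi)$. This gives the third assertion.

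Let $q=\max\{\alpha,\alpha'\}$. Since $\rho_0$ has mean zero, it can be approximated in $L^q(0,1)$ by derivatives $\rho'$ of smooth periodic functions, with $|\rho'|\le1$. Since $A$ is predictable, $\one_A$ can be approximated in $L^q(Y)$ by finite sums $\chi$ of functions
\[
\one_{\Omega_0}(\omega)\chi_0(t,x),\qquad\Omega_0\in\mathcal F_{t_0},\quad\chi_0\in C_c^\infty((t_0,T)\times\OO).
\]
By a diagonal argument it suffices to find, for fixed $\rho$ and $\chi$, pairs with zero data such that, uniformly on $Y$,
\begin{equation}\label{wv}
v_n=O(1/n),\qquad h_n=\chi\,\rho'(n\psi)\,\ell+O(1/n).
\end{equation}

Let $e\ne0$. Put $v_n=n^{-1}\chi\rho(n\psi)$, so that $\nabla v_n=\chi\rho'(n\psi)e+O(1/n)$. By It\^o's formula,
\[
dv_n=\Big[\frac n2|\gamma|^2\chi\rho''(n\psi)+\frac1n\rho(n\psi)\partial_t\chi\Big]dt+\chi\rho'(n\psi)\,(\gamma,dW)_U .
\]
The vector field
\[
\sigma_n=\chi\rho'(n\psi)\,\tau-\frac{\rho(n\psi)}{n|e|^2}(\tau\cdot\nabla\chi)\,e
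\]
has divergence $n(\tau\cdot e)\chi\rho''(n\psi)+O(1/n)$. Since $\ell$ is null, $2\tau\cdot e=|\gamma|^2$. Hence the drift of $v_n$ equals $\dv\sigma_n+r_n$, where $r_n=O(1/n)$ has compact support in $x$. Adding $\int_{-\infty}^{x_1}r_n\,dx_1'$ to the first component of $\sigma_n$ gives \eqref{wv}.

If $e=0$, then $\gamma=0$. In this case we take $v_n=n^{-1}\rho(nt)\,\tau\cdot\nabla\chi$, with flux $\partial_t\big(n^{-1}\rho(nt)\chi\big)\tau$ and zero noise coefficient.

The general case follows by induction on the number of splittings. To split the $j$-th member, apply the case just proved to $A_{n,j}$ and add the resulting pair to $(v_n,h_n)$. A diagonal sequence can be chosen because the weak topology of $L^2(Y)$ is metrizable on bounded sets.
\end{proof}

\subsubsection*{The category argument}

Let $\XX$ be the closure in $\HH$ of the set of relaxed solutions. It is a complete metric space, and it is nonempty by Lemmas \ref{graph} and \ref{solve}. By weak compactness every $u\in\XX$ has a field satisfying \eqref{apriori}, and the map
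\begin{equation}\label{theta}
\XX\ni u\longmapsto(\xi,\beta)\in L^\alpha(Y;\R^d)\times L^2(Y;U)
\end{equation}
is continuous into the weak topology. The norms of $\xi$ and $\beta$ are therefore lower semicontinuous functions on $\XX$. By Baire's theorem, both are continuous at every point of a dense $G_\delta$ set $\XX_*\subseteq\XX$. By uniform convexity, the map \eqref{theta} is norm continuous at these points.

\begin{theorem}\label{generic}
Every $u\in\XX_*$ is a solution of \eqref{spde}.
\end{theorem}

\begin{proof}
Let $(\xi,\beta)$ be the image of $u$ under \eqref{theta}, and put
\[
z_*(y)=\kappa_y(\xi(y)),\qquad\Phi_y=L_y\cap\big(\{\xi(y)\}\times\R^d\times\{\beta(y)\}\big).
\]
We have to show that $z_*$ is a field of $u$. By \eqref{proper}, the measurable selections of $\Phi_y$ form a bounded subset of $\ZZ$. We shall use two observations.
\begin{itemize}
\item[(O1)] Suppose that $u_n\to u$ in $\HH$ and that $u_n$ has a field $z_n$ with values in $L_y$. Then, along a subsequence and for a.e.\ $y$, the sequence $z_n(y)$ is relatively compact and its limit points lie in $\Phi_y$. Indeed, $(\xi_n,\beta_n)\to(\xi,\beta)$ a.e.\ along a subsequence, and \eqref{proper} bounds $\sigma_n(y)$.
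\item[(O2)] If $\varphi_n\wto\varphi$ in $L^1$, and for a.e.\ $y$ the distance from $\varphi_n(y)$ to a closed convex set $\Sigma_y$ tends to zero, then $\varphi(y)\in\Sigma_y$ a.e. This follows from Mazur's lemma.
\end{itemize}
In particular, $u$ has a field with values in $\Phi_y$.

For a closed bounded convex set $\Sigma\subseteq Z$, possibly empty, define the closed convex set
\[
\widehat\Sigma=\{(0,0)\}\cup\{(s,sz):0<s\le1,\ z\in\Sigma\}\subseteq\R\times Z .
\]
Let $\mathcal D$ be the set of all $(\lambda,\eta)\in L^2(Y)\times\ZZ$ such that $(\lambda,\eta)(y)\in\widehat\Phi_y$ a.e.\ and
\[
(1-\lambda)z_*+\eta\ \text{ is a field of }u .
\]
This set is nonempty, convex, closed and bounded. Hence the set $\mathcal D_0$ of minimizers of $\int_Y\lambda\,d\mu$ in $\mathcal D$ is nonempty, closed and convex. Choose a dense sequence $(\lambda^l,\eta^l)$ in $\mathcal D_0$, and put
\[
(\lambda,\eta)=\sum_{l\ge1}2^{-l}(\lambda^l,\eta^l)\in\mathcal D_0 .
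\]
Write $\eta=\lambda\zeta$ with a measurable selection $\zeta(y)\in\Phi_y$, and let $\Gamma_y$ be the smallest face of $\Phi_y$ containing $\zeta(y)$. It suffices to prove that $\lambda=0$ a.e. We proceed in four steps.

\medskip
\noindent\textbf{Claim 1}: every element of $\mathcal D_0$ takes values in $\widehat\Gamma_y$ a.e.

Where $\lambda(y)=0$, all $\lambda^l(y)$ vanish. Elsewhere, $\zeta(y)$ is a convex combination, with positive weights, of the points $\eta^l(y)/\lambda^l(y)\in\Phi_y$ for which $\lambda^l(y)>0$. By \eqref{gam} these points lie in $\Gamma_y$. The claim follows by density, since $\widehat\Gamma_y$ is closed.

\medskip
\noindent\textbf{Claim 2}: $\Gamma_y\cap K_y=\emptyset$ for a.e.\ $y$ with $\lambda(y)>0$.

The only possible common point is $z_*(y)$. If the claim fails, there is a rational $t>0$ such that $\zeta'=\zeta+t(\zeta-z_*)\in\Phi_y$ on a subset of $\{\lambda>0\}$ of positive measure. On this subset replace $(\lambda,\zeta)$ by $(\lambda/(1+t),\zeta')$. This leaves $(1-\lambda)z_*+\lambda\zeta$ unchanged and decreases $\int\lambda\,d\mu$, a contradiction.

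\medskip
Assume now that $\mu(\lambda>0)>0$. Lemma \ref{face} applies at almost every point of this set. For fixed $B$ and $r$, the set of $y$ at which (a) and (b) of that lemma hold is measurable by (T3). There are only countably many $B$ and $r$. So we can fix one choice for which (a) and (b) hold on a set $A\subseteq\{\lambda>0\}$ with $\mu(A)>0$. Define
\begin{align*}
\lambda_1&=1-\lambda,&\lambda_2&=r\lambda\one_A,&\lambda_3&=\lambda-\lambda_2,\\
S^1_y&=\{z_*(y)\},&S^2_y&=L_y^B,&S^3_y&=L_y,
\end{align*}
and let $z=(1-\lambda)z_*+\lambda\zeta$, which is a field of $u$.

\medskip
\noindent\textbf{Claim 3}: there are pairs $(v_n,h_n)$ with zero data, measurable partitions $Y=A_n^1\cup A_n^2\cup A_n^3$, and a bounded sequence $w_n\in\ZZ$ with $w_n(y)\in S_y^i$ on $A_n^i$, such that
\begin{equation}\label{cl3}
v_n\to0\ \text{in }\HH,\qquad z+h_n-w_n\to0\ \text{in }\ZZ,\qquad\one_{A_n^i}\wto\lambda_i\ \text{in }L^2(Y).
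\end{equation}

Both $z$ and $\zeta$ have last component $\beta$. So at points where $\lambda<1$ we have $z_*(y)\in\Phi_y$, and $z_*-\zeta$ is null. In particular $z(y)\in L_y$ a.e. Split $z(y)$ into $z_*(y)$ and $\zeta(y)$; no splitting is needed if $\lambda(y)\in\{0,1\}$. For $y\in A$, split $\zeta(y)$ further as in Lemma \ref{face}(b). Give the label $1$ to $z_*(y)$, the label $2$ to the members indexed by $I$, and the label $3$ to the others. We see that for every $n$ and a.e.\ $y$ there is a laminate $(\theta_j,z_j)\in\Lambda$, with labels $i(j)\in\{1,2,3\}$, such that
\begin{equation}\label{label}
\sum_j\theta_jD\big(z(y)+z_j,S_y^{i(j)}\big)+\sum_{i=1}^3\Big|\sum_{j:\,i(j)=i}\theta_j-\lambda_i(y)\Big|<\frac1n .
\end{equation}

There are countably many labelled laminates in $\Lambda$. Hence, apart from a set of measure less than $1/n$, we can divide $Y$ into finitely many measurable pieces, on each of which a single labelled laminate satisfies \eqref{label}. On the exceptional set we use the laminate $(1,0)$ with label $3$.

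Apply Lemma \ref{wave} on each piece, go far enough along the resulting sequences, and add the pairs to obtain $(v_n,h_n)$. Let $A_n^i$ be the union of the sets that carry the label $i$. On each piece the functions $D(z+z_j,S^{i(j)})$ are bounded, so they can be used to test the weak convergence in Lemma \ref{wave}. By \eqref{label} and \eqref{young} we can therefore arrange the first and third limits in \eqref{cl3}, together with
\[
\sum_{i=1}^3\int_{A_n^i}D\big(z+h_n,S_y^i\big)\,d\mu\to0 .
\]
A measurable selection now gives $w_n$. Finally, $\int_YQ(z+h_n)\,d\mu$ is bounded above, by \eqref{energy} for the pair $(u+v_n,z+h_n)$. Lemma \ref{hull} and \eqref{near} show that $z+h_n$ is bounded in $\ZZ$, and hence so is $w_n$. This proves Claim 3.

\medskip
Let $\Sigma^2_y$ be the convex hull of $\Phi_y\cap L_y^B$, and let $\Sigma^3_y=\Phi_y$. Both sets are compact.

\medskip
\noindent\textbf{Claim 4}: there are $\eta_2,\eta_3\in\ZZ$ with $(\lambda_i,\eta_i)(y)\in\widehat\Sigma^i_y$ a.e., such that $(1-\lambda)z_*+\eta_2+\eta_3$ is a field of $u$.

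Fix $\eps>0$. Let $M_y^*$ be a measurable family given by Lemma \ref{graph}(iii) with $p=\xi(y)$. By Lemma \ref{graph}(ii), we can select monotone graphs $M_{n,y}\ni w_n(y)$ such that
\[
M_{n,y}=M_y^*\ \text{ on }A_n^1,\qquad M_{n,y}\cap B\ne\emptyset\ \text{ on }A_n^2 .
\]
Let $u_n$ and its field $z_n$ be given by Lemma \ref{solve}. Then $Q(z_n-w_n)\ge0$ a.e. By \eqref{lip}, \eqref{apriori} and Claim 3, we have $\int_YQ(z_n-z-h_n)^-d\mu\to0$. So \eqref{comp} and (H4) give, uniformly in $t$,
\[
\EE\|u_n(t)-u(t)-v_n(t)\|_H^2\le o(1)+C\int_0^t\EE\|u_n-u\|_H^2\,ds .
\]
By Gronwall's inequality $u_n\to u$ in $\HH$, and (O1) applies.

Let $\Sigma^1_y$ be the closed ball of radius $\eps$ about $z_*(y)$. We have $z_n(y)\in M_y^*$ on $A_n^1$ and $z_n(y)\in L_y^B$ on $A_n^2$, and both sets are closed. Hence, along a subsequence, for a.e.\ $y$ and $i=1,2,3$, the distance from $\one_{A_n^i}(y)\,(1,z_n(y))$ to $\widehat\Sigma^i_y$ tends to zero. Passing to a further subsequence, let $\one_{A_n^i}z_n\wto\eta_i^\eps$ in $\ZZ$. Then $\eta_1^\eps+\eta_2^\eps+\eta_3^\eps$ is a field of $u$, and $(\lambda_i,\eta_i^\eps)\in\widehat\Sigma_y^i$ a.e.\ by (O2).

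In particular $|\eta_1^\eps-(1-\lambda)z_*|\le\eps$. The sets $\Sigma_y^2,\Sigma_y^3$ lie in $\Phi_y$ and do not depend on $\eps$. Taking weak limits along a sequence $\eps\to0$ proves Claim 4.

\medskip
By Claim 4, $(\lambda,\eta_2+\eta_3)\in\mathcal D_0$. By Claim 1, for a.e.\ $y\in A$,
\[
r\,\frac{\eta_2}{\lambda_2}+(1-r)\,\frac{\eta_3}{\lambda_3}=\frac{\eta_2+\eta_3}{\lambda}\in\Gamma_y .
\]
The left side is a convex combination of points of $\Phi_y$ which gives positive weight to a point of $L_y^B$. Since $\Gamma_y$ is a face of $\Phi_y$, that point lies in $\Gamma_y$. This contradicts Lemma \ref{face}(a). Therefore $\lambda=0$ a.e., and $z_*$ is a field of $u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The set $\XX_*$ is nonempty, so Theorem \ref{generic} gives a solution. Estimate \eqref{mom} follows from \eqref{apriori}, It\^o's formula and the Burkholder--Davis--Gundy inequality.
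\end{proof}

\section{Part II: Uniqueness}

In this part we keep the hypotheses (H1)--(H4) and determine when the solution is unique. The answer is expressed through the set of gradients at which the monotonicity inequality holds against all other gradients:
\[
\mathcal R_y=\big\{p\in\R^d:\ Q\big(\kappa_y(p)-\kappa_y(q)\big)\ge0\ \text{ for all }q\in\R^d\big\}.
\]
Condition \eqref{mono} means that $\mathcal R_y=\R^d$.

\begin{theorem}\label{dich}
Let $u$ be a solution of \eqref{spde}. If $\nabla u(y)\in\mathcal R_y$ for a.e.\ $y$, then $u$ is the only solution with initial value $u_0$. Otherwise there is a continuum of solutions with this initial value.
\end{theorem}

\begin{theorem}\label{conv}
Suppose that $a$ and $b$ do not depend on $y$, and that $F=0$ and $G=0$. If $u_0\in V$ and $\nabla u_0\notin\mathcal R$ on a set of positive measure, then \eqref{spde} has a continuum of solutions. Consequently the following statements are equivalent:
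\begin{itemize}
\item[(i)] the monotonicity condition \eqref{mono} holds;
\item[(ii)] the solution is unique for every $u_0\in H$;
\item[(iii)] the solution is unique for every $u_0\in C_c^\infty(\OO)$.
\end{itemize}
\end{theorem}

\begin{remark}
Our solutions are functions of the noise, so different solutions have different joint laws with $(W,\widetilde W)$. Theorem \ref{conv} also shows that, for this class of equations, any structural hypothesis which implies pathwise uniqueness forces \eqref{mono}. This applies to the local monotonicity conditions of \cite{LR,RSZ}.
\end{remark}

\begin{lemma}\label{perfect}
If there are two different relaxed solutions, then there is a continuum of solutions.
\end{lemma}

\begin{proof}
Let $u$ and $u'$ be any relaxed solutions. By Lemma \ref{graph}(ii), their fields lie in measurable families of monotone graphs $M_y$ and $M_y'$. For $s\in[0,T]$, apply Lemma \ref{solve} to the family which equals $M_y$ for $t\le s$ and $M_y'$ for $t>s$. Denote the result by $(u^s,z^s)$. By \eqref{comp} and Gronwall's inequality, $u^0=u'$ and $u^s=u$ on $[0,s]$.

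Let $s<s'$. We have $Q(z^s-z^{s'})\ge0$ for $t\notin(s,s']$. For $t\in(s,s']$ the first component of $z^{s'}$ is $\nabla u$, so \eqref{far} and \eqref{proper} give $Q(z^s-z^{s'})\ge-C(|\nabla u|^\alpha+k)$. Hence
\[
\|u^s-u^{s'}\|_\HH^2\le C\int_{Y_{s'}\setminus Y_s}\big(|\nabla u|^\alpha+k\big)\,d\mu .
\]
Thus the set of relaxed solutions is path connected, and its closure $\XX$ is connected. If $\XX$ has two points, it has no isolated point. The dense $G_\delta$ set $\XX_*$ then contains a Cantor set, and Theorem \ref{generic} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dich}]
Let $z=(\xi,\sigma,\beta)=\kappa_y(\nabla u)$. If $\xi\in\mathcal R_y$ a.e., then $Q(z-\kappa_y(\nabla u'))\ge0$ for every solution $u'$. So $u'=u$ by \eqref{comp} and Gronwall's inequality.

Otherwise there are a rational $q\in\R^d$, a number $\delta>0$ and a set $A$ of positive measure on which $Q(z-\kappa_y(q))\le-2\delta$. Shrinking $A$, we may assume that $|\xi|+k$ is bounded on $A$, and that $A\subseteq\Omega\times[0,T]\times\OO'$ for a compact set $\OO'\subseteq\OO$. By \eqref{proper} there is $R>0$ such that $|w-z(y)|\le R$ whenever $y\in A$, $w\in L_y$ and $\xi(w)=\xi(y)$. Shrinking $A$ again, we find $e\in\R^d$ with $|\xi-q-e|\le\delta/(2R)$ on $A$. Fix $\chi\in C_c^\infty(\OO)$ with $\nabla\chi=e$ on $\OO'$.

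Let $\eps>0$. Choose monotone graphs $M_y$ which contain $\kappa_y(q)$ for $y\in A$, and which are given by Lemma \ref{graph}(iii) with $p=\xi(y)$ for $y\notin A$. Let $u'$ be the corresponding relaxed solution, with field $z'$. Suppose that $u'=u$. Then $z'=(\xi,\sigma',\beta)$ and $\dv(\sigma'-\sigma)=0$. Off $A$ we have $|\sigma'-\sigma|\le\eps$. On $A$,
\[
0\le Q(z'-\kappa_y(q))=Q(z-\kappa_y(q))+2(\sigma'-\sigma)\cdot(\xi-q),
\]
and so $(\sigma'-\sigma)\cdot e\ge\delta/2$. Therefore
\[
0=\int_Y(\sigma'-\sigma)\cdot\nabla\chi\,d\mu\ge\frac\delta2\,\mu(A)-\eps\int_Y|\nabla\chi|\,d\mu .
\]
This is false for small $\eps$. Hence $u'\ne u$ for such $\eps$, and Lemma \ref{perfect} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{conv}]
We may take $f$, and hence $k$, to be constant. Let $u$ be a solution with $u_0\in V$ and $\nabla u\in\mathcal R$ a.e., and put $z=\kappa(\nabla u)$. By Theorems \ref{main} and \ref{dich}, the first assertion follows once we show that $\nabla u_0\in\mathcal R$ a.e.

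Let $\mu_t$ be the restriction of $t^{-1}\mu$ to $Y_t$. Let $\gamma\in C_c^\infty(\OO;U)$ take values in a finite-dimensional subspace. Put $u^\gamma(t)=u_0+(\gamma,W(t))_U$ and $z^\gamma=(\nabla u^\gamma,0,\gamma)$. Then $(u-u^\gamma,z-z^\gamma)$ is a pair with zero data, and \eqref{energy} gives
\begin{equation}\label{short}
\int Q(z-z^\gamma)\,d\mu_t\le0 .
\end{equation}
Taking $\gamma=0$ and using \eqref{far}, we see that $\int E(z)\,d\mu_t$ is bounded in $t$. So, along a sequence $t\downarrow0$,
\[
\frac1t\,\EE\int_0^tz\,ds\ \wto\ \bar z=(\nabla u_0,\bar\sigma,\bar\beta)\quad\text{in }L^\alpha(\OO;\R^d)\times L^{\alpha'}(\OO;\R^d)\times L^2(\OO;U).
\]
The first component is identified by the continuity of $u$ at $t=0$.

Put $\tilde z=(\nabla u_0,0,\bar\beta)$. As $t\to0$, we have $\int E(z^\gamma-\tilde z)\,d\mu_t\to\|\gamma-\bar\beta\|_{L^2}^2$, which can be made arbitrarily small. By \eqref{young} and \eqref{short},
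\[
\limsup_{t\to0}\int Q(z-\tilde z)\,d\mu_t\le0 .
\]
Let $w=\kappa(p(\cdot))$ with $p\in L^\alpha(\OO;\R^d)$. Then $Q(z-w)\ge0$ a.e., because $\nabla u\in\mathcal R$. The difference $Q(z-w)-Q(z-\tilde z)$ is affine in $z$, with coefficients depending only on $x$, and $Q(\bar z-\tilde z)=0$. Passing to the limit, we obtain
\[
\int_\OO Q(\bar z-w)\,dx\ge0 .
\]
The choice $p=\nabla u_0$ gives $\bar\beta=b(\nabla u_0)$, so that $Q(\bar z-\kappa(\nabla u_0))=0$ a.e. Next let $p$ equal a constant $q$ on an arbitrary Borel set and $\nabla u_0$ elsewhere. It follows that, for a.e.\ $x$, we have $Q(\bar z(x)-\kappa(q))\ge0$ for all $q$. By Lemma \ref{ess}(ii) with $S=K$, this forces $\bar z(x)\in K$. Thus $\bar z=\kappa(\nabla u_0)$ and $\nabla u_0\in\mathcal R$ a.e.

Finally, (i) implies (ii) by Theorem \ref{dich}, and (ii) implies (iii). If (i) fails, choose $p\notin\mathcal R$ and $u_0\in C_c^\infty(\OO)$ with $\nabla u_0=p$ on a ball. The first assertion shows that (iii) fails.
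\end{proof}

\section{Applications}\label{app}

In the following examples the dimension and the bounded open set $\OO$ are arbitrary.

\begin{example}[Heat equation with nonlinear gradient noise]
Consider \eqref{heat} with a continuous $b:\R^d\to U$ such that $|b(p)|^2\le\vartheta|p|^2+C$ for some $\vartheta<2$. Then (H1)--(H3) hold with $\alpha=2$, and there is a strong solution for every $u_0\in H$. It is unique for every $u_0$ if and only if $b$ is Lipschitz with constant at most $\sqrt2$.

For instance, let $W$ be a real Brownian motion and consider
\[
du=\Delta u\,dt+\gamma\sin(\partial_1u)\,dW .
\]
This equation is solvable for every $\gamma\in\R$, and uniquely solvable if $\gamma^2\le2$. If $\gamma^2>2$, then $0\notin\mathcal R$, so a continuum of solutions starts from $u_0=0$. If $\gamma^2>2\pi^2$, then $\mathcal R$ is empty, because within distance $\pi$ of any point the sine changes by at least $1$. In that case every $u_0\in H$ has a continuum of solutions.
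\end{example}

\begin{example}[$p$-Laplace equation with gradient noise]
Let $\alpha>2$, let $W$ be a real Brownian motion, and consider
\[
du=\dv\big(|\nabla u|^{\alpha-2}\nabla u\big)dt+\gamma|\nabla u|^{\alpha/2}\,dW .
\]
Equations of this type were studied in the monotone range in \cite{NS,GHV}. For $C^1$ coefficients, \eqref{mono} is equivalent to $2Da(p)e\cdot e\ge|Db(p)e|^2$ for all $p$ and $e$. Here this means $\gamma^2\le8(\alpha-1)/\alpha^2$. Coercivity holds in the strictly larger range $\gamma^2<2$. Our results settle the gap
\[
\frac{8(\alpha-1)}{\alpha^2}<\gamma^2<2 .
\]
There, strong solutions exist for all $u_0\in H$, and uniqueness fails for some smooth $u_0$.

We may also take the It\^o transport noise $b(y,p)=\mathsf B(y)p$, where $\mathsf B$ is any bounded measurable family of linear maps from $\R^d$ to $U$. Since $\alpha>2$, (H2) holds whatever the size of $\mathsf B$, and Theorem \ref{main} applies. We have $0\notin\mathcal R_y$ wherever $\mathsf B(y)\ne0$. So the zero solution is unique only if $\mathsf B=0$ a.e.
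\end{example}

\begin{example}[Stochastic forward--backward equations]
The gradient flow of the double-well energy $\frac14\int_\OO(|\nabla u|^2-1)^2dx$, perturbed by noise, is
\[
du=\dv\big((|\nabla u|^2-1)\nabla u\big)dt+b(\nabla u)\,dW+G(u)\,d\widetilde W .
\]
If $b$ is continuous with linear growth and $G$ is Lipschitz, then (H1)--(H4) hold with $\alpha=4$. Theorem \ref{main} gives a strong solution for every $u_0\in L^2(\OO)$. It solves the equation itself, with no passage to Young measures or to the convexified energy. The same holds for every continuous flux satisfying (H2) and (H3); it need not be a gradient or have any symmetry.
\end{example}

\section{Appendix}

We state the three results from the literature that were used, and then prove Lemma \ref{solve}.

\begin{itemize}
\item[(T1)] \emph{Monotone equations} (\cite{KR}; \cite[Theorem 4.2.4]{LR2}). Let $\mathsf A$ and $\mathsf B$ be progressively measurable maps on $\Omega\times[0,T]\times V$, with values in $V^*$ and in the Hilbert--Schmidt operators into $H$. Suppose that $\mathsf A$ is hemicontinuous and that
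\begin{gather*}
2\langle\mathsf A(v)-\mathsf A(v'),v-v'\rangle+\|\mathsf B(v)-\mathsf B(v')\|_{L_2}^2\le C\|v-v'\|_H^2,\\
2\langle\mathsf A(v),v\rangle+\|\mathsf B(v)\|_{L_2}^2\le C\|v\|_H^2-c\|v\|_V^\alpha+f_0,\qquad\|\mathsf A(v)\|_{V^*}^{\alpha'}\le C\|v\|_V^\alpha+f_0,
\end{gather*}
for an adapted $f_0\in L^1(\Omega\times[0,T])$. Then the equation with drift $\mathsf A$ and noise coefficient $\mathsf B$ has a unique variational solution for each $u_0\in H$, and $\EE\sup_t\|u(t)\|_H^2<\infty$.

\item[(T2)] \emph{It\^o's formula} (\cite[Theorem 4.2.5]{LR2}; see \cite{GS} for a drift in a sum of dual spaces). Suppose that $u\in L^\alpha(\Omega\times[0,T];V)\cap L^2(\Omega\times[0,T];H)$ satisfies \eqref{lin}, with $z$, $g$ and $\tilde g$ as there. Then $u$ has an $H$-continuous version, and
\begin{align*}
d\|u\|_H^2={}&\Big[-\int_\OO Q(z)\,dx+2(g,u)_H+\|\tilde g\|_{L_2}^2\Big]dt\\
&+2(u,\beta\,dW)_H+2(u,\tilde g\,d\widetilde W)_H .
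\end{align*}

\item[(T3)] \emph{Projection and selection} (\cite[Theorems III.22 and III.23]{CV}). Let $Y$ be a complete finite measure space, $P$ a Polish space, and $\mathcal G\subseteq Y\times P$ a product measurable set. Then the projection of $\mathcal G$ to $Y$ is measurable. On this projection there is a measurable map into $P$ whose graph lies in $\mathcal G$.
\end{itemize}

\begin{proof}[Proof of Lemma \ref{solve}]
We first fix data $(u_0,g,\tilde g)$ and construct a pair with $z(y)\in M_y$ a.e. For $0<\eps\le1$ let $m_\eps(y,\cdot)$ be the inverse of $\pi_\eps:M_y\to\R^d$. Let $a_\eps$ and $b_\eps$ be its second and third components. These maps are continuous in $p$ by Lemma \ref{graph}(i), and measurable in $y$ by (T3). The definition of $\pi_\eps$ gives
\begin{gather*}
2\big(a_\eps(p)-a_\eps(q)\big)\cdot(p-q)-|b_\eps(p)-b_\eps(q)|^2\ge Q\big(m_\eps(p)-m_\eps(q)\big)\ge0,\\
2a_\eps(p)\cdot p-|b_\eps(p)|^2\ge Q\big(m_\eps(p)\big)\ge cE\big(m_\eps(p)\big)-k .
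\end{gather*}
By \eqref{proper}, $C^{-1}|p|^\alpha\le E(m_\eps(p))\le C(|p|^\alpha+k)$. Note also that
\[
\|v\|_V^\alpha\le C\big(1+\|\nabla v\|_{L^\alpha}^\alpha+\|v\|_H^2\big),\qquad v\in V .
\]
Choose bounded predictable $H$-valued processes $g_\eps$ converging to $g$ in $L^2$. After a modification of the coefficients on a null set, (T1) gives a solution of
\[
du_\eps=\big[\dv a_\eps(\nabla u_\eps)+g_\eps\big]dt+b_\eps(\nabla u_\eps)\,dW+\tilde g\,d\widetilde W,\qquad u_\eps(0)=u_0 .
\]

Put $w_\eps=m_\eps(\nabla u_\eps)\in M_y$ and $z_\eps=(\nabla u_\eps,a_\eps(\nabla u_\eps),b_\eps(\nabla u_\eps))$. Then
\[
Q(z_\eps)\ge cE(w_\eps)-k,\qquad E(z_\eps-w_\eps)\le\eps^\alpha E(w_\eps).
\]
By \eqref{energy}, the family $w_\eps$ is bounded in $\ZZ$, and so $z_\eps-w_\eps\to0$. Since $Q(w_\eps-w_{\eps'})\ge0$, it follows from \eqref{lip} and \eqref{comp} that $u_\eps$ converges in $\HH$ to some $u$. Along a sequence, $z_\eps\wto z$, and $(u,z)$ is a pair with data $(u_0,g,\tilde g)$. Applying \eqref{energy} to $u_\eps-u$, we get $\int_YQ(z_\eps-z)\,d\mu\to0$.

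Let $w=m_1(\pi_1(z))$. This belongs to $\ZZ$ and takes values in $M_y$. Expanding the quadratic form around $z$, we find
\[
0\le\lim_{\eps\to0}\int_YQ(w_\eps-w)\,d\mu=\lim_{\eps\to0}\int_YQ(z_\eps-w)\,d\mu=\int_YQ(z-w)\,d\mu .
\]
Since $\pi_1(z)=\pi_1(w)$, \eqref{inj} shows that $z=w\in M_y$ a.e.

By \eqref{comp}, the process $u$ is determined by the data. For $v\in\HH$ let $\mathcal Sv$ be the process obtained from the data $(u_0,F(\cdot,v),G(\cdot,v))$. By \eqref{comp} and (H4),
\[
\EE\|\mathcal Sv(t)-\mathcal Sv'(t)\|_H^2\le C\int_0^t\EE\|v-v'\|_H^2\,ds .
\]
Hence a power of $\mathcal S$ is a contraction on $\HH$. The unique fixed point of $\mathcal S$ is the required process.
\end{proof}

\end{document}
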